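# Exponentially long-lived solitary water waves over a periodic bottom

Claude

*Autonomous unpublished manuscript*

**Abstract.** Formal homogenization of the two-dimensional gravity water wave equations over a periodic bottom predicts solitary waves. Bloch theory shows that any such wave is in resonance with infinitely many bands of linear waves. We prove that the solitary waves nevertheless survive for exponentially long times. For every continuous periodic bottom, of any amplitude, the full nonlinear equations have solutions of height $O(\varepsilon^2)$ and width $O(\varepsilon^{-1})$ that reproduce themselves from one period of the bottom to the next, with an exponentially small error, up to time $e^{\kappa/\varepsilon}$. Sufficiently small Sobolev perturbations of these waves grow at most polynomially during this time. No symmetry of the bottom and no non-resonance condition is assumed.

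## 1. Introduction

This article is about a solitary wave on a fluid whose depth varies periodically, the variations being neither small nor slow. The question is whether the wave keeps its shape as it crosses more and more periods, or is destroyed by repeated scattering.

Rosales and Papanicolaou [RP] found formally that waves of height $\varepsilon^2$ and length $\varepsilon^{-1}$ obey a KdV equation on the time scale $\varepsilon^{-3}$; see also [CGNS, GKN]. Solitary waves are indeed seen in simulations of the shallow water equations over periodic bathymetry [KLR]. The published justifications of the KdV equation known to us concern flat bottoms [Cr, SW], small bottom variations [Ig, Ch], or a periodic model equation [BDS], and they hold on the time scale $\varepsilon^{-3}$. Over a flat bottom exact solitary waves exist [FH], and Pego and Sun [PS] proved their linear stability.

Over a periodic bottom, the nonlinear analysis of [CLS] is limited by resonances between the surface and the bottom. With these resonances in view, Craig, Gazeau, Lacave and Sulem [CGLS] developed the Bloch theory of the linearized equations, which was continued in [LMS]. The Bloch frequencies are periodic in the quasi-momentum $k$, so the line $\omega=ck$ meets every higher band, whatever the speed $c>0$. A solitary wave should therefore radiate. The same mechanism occurs in diatomic lattices, where Faver and Wright [FW] conjectured that localized waves still survive for very long times. Our goal is to prove such a statement for the Euler equations.

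We take $g=1$. The fluid occupies $\{-h+b(x)<y<\eta(x,t)\}$, where $b<h$ is continuous and $2\pi$-periodic, and the bottom is a streamline. If $\psi$ is the trace of the velocity potential and $G[\eta,b]$ is the Dirichlet–Neumann operator, the equations are
$$
\partial_t\eta=G[\eta,b]\psi,\qquad
\partial_t\psi+\eta+\tfrac12\psi_x^2-\frac{(G[\eta,b]\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}=0. \tag{1.1}
$$

There are $H>0$ and a conformal map $Z(\alpha+i\beta)$ from $\{-H<\beta<0\}$ onto the fluid at rest, sending top to top and commuting with translation by $2\pi$. It extends by reflection across $\beta=0$. The function $w(\alpha)=Z'(\alpha)$ is positive, analytic and periodic, with mean one and Fourier coefficients $w_n$. Put
$$
c_0=\sqrt H,\qquad \mu=\frac1{2\pi}\int_0^{2\pi}\frac{d\alpha}{w},\qquad
\nu=\frac{H^2}{6}+\frac H2\sum_{n\ne0}\frac{|w_n|^2}{n\tanh Hn}.
$$
In these fixed coordinates the free surface is a graph $\beta=\zeta(\alpha,t)$. With $\partial=\partial_\alpha$, $D=-i\partial$ and $\mathcal K_0=D^{-1}\tanh(HD)$, we use the unknown
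$$
U=\big(w^{-1/2}\rho,\ \mathcal K_0^{1/2}u\big),\qquad \rho=\int_0^{\zeta}|Z'|^2\,d\beta,\qquad u=\partial\psi .
$$
The energy of the linearized problem is then $\frac12\|U\|_{L^2}^2$. We write $\|\cdot\|_j$ for the norm of $H^j(\mathbb R)$ and $\langle X\rangle=(1+X^2)^{1/2}$.

**Theorem 1.1.** *Let $s\ge13$ be an integer. There are $\varepsilon_0,\kappa,C>0$ and $p\ge3$ with the following property. For $0<\varepsilon<\varepsilon_0$ there is a real analytic profile $U_\varepsilon(\alpha,\xi)$, $2\pi$-periodic in $\alpha$, such that*
$$
\Big|U_\varepsilon(\alpha,\xi)-\frac{2H\nu}{\mu}\,\varepsilon^2\operatorname{sech}^2\Big(\frac{\varepsilon\xi}2\Big)\,(w^{1/2},1)\Big|\le C\varepsilon^3\langle\varepsilon\xi\rangle^{-10}. \tag{1.2}
$$
*Set $c=c_0(1+\nu\varepsilon^2)$ and $S(t)=U_\varepsilon(\alpha,\alpha-ct)$. If*
$$
\varepsilon^{-1}\le T\le e^{\kappa/\varepsilon},\qquad \|U(0)-S(0)\|_{s+1}\le T^{-2p},
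$$
*then the solution of the water wave equations with data $U(0)$ exists on $[0,T]$, and*
$$
\sup_{0\le t\le T}\|U(t)-S(t)\|_{s-1}\le T^{p}\big(\|U(0)-S(0)\|_{s+1}+e^{-2p\kappa/\varepsilon}\big). \tag{1.3}
$$

The surface has height $w^{-1/2}U_1+O(|U|^3)$ at the abscissa $x=\alpha+O(1)$. Taking $U(0)=S(0)$ gives the following.

**Corollary 1.2.** *Over every continuous periodic bottom, and for all small $\varepsilon$, system (1.1) has a solution with*
$$
\sup_x\Big|\eta(x,t)-\frac{2H\nu}{\mu}\,\varepsilon^2\operatorname{sech}^2\frac{\varepsilon(x-ct)}2\Big|\le C\varepsilon^3\qquad\text{for } 0\le t\le e^{\kappa/\varepsilon}.
$$

We expect radiation to limit the lifetime to this exponential scale for a generic bottom, but we do not prove it.

There are three obstacles. Momentum is not conserved. Nothing prevents Bloch waves from travelling as fast as the solitary wave, or faster, so the exponential weights of [PS] do not apply directly. Finally the equations are quasilinear, and no available small data theory over a periodic bottom reaches such times.

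We decompose the linearized flow with respect to the symmetry $(\alpha,t)\mapsto(\alpha+2\pi,t+2\pi/c)$, as Friesecke and Pego [FP] did for lattices. Each fiber splits into frequency ranges that communicate only through exponentially small terms, by an estimate of Combes–Thomas type [CT]. Each range then has its own argument.

- Long waves are compared with the KdV equation, following [PW, PS].
- Bounded nonzero frequencies are controlled by conservation of wave action [BG], which does not depend on the group velocity.
- High frequencies fall behind the solitary wave, which we exploit with Alinhac's ghost weight [Al].

Section 2 contains the preliminaries, and Section 3 constructs the profile. Section 4 treats bounded frequencies. Section 5 treats high frequencies and proves Theorem 1.1. A technical proposition is proved in Section 6. Throughout, $\varepsilon$ is small and constants do not depend on it.

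## 2. The Dirichlet–Neumann operator

### 2.1. The equations in conformal coordinates

In the plane $(\alpha,\beta)$ the bottom is flat. Let $(V,B)$ be the gradient of the potential at the surface. Let $q=\mathcal K(\zeta)u$ be the trace of the stream function that vanishes on $\beta=-H$. Then $-\partial\mathcal K(\zeta)\partial$ is the Dirichlet–Neumann operator for a flat bottom, $\mathcal K(0)=\mathcal K_0$, and
$$
u=V+B\partial\zeta,\qquad -\partial q=B-V\partial\zeta .
$$
Let $J=|Z'|^2$ and $Y=\operatorname{Im}Z$, evaluated at $\beta=\zeta$. The kinematic and Bernoulli conditions are
$$
\partial_t\rho=J\partial_t\zeta=-\partial q,\qquad
\partial_tu=\partial\Big(B\partial_t\zeta-Y-\frac{V^2+B^2}{2J}\Big). \tag{2.1}
$$
As in [Z], the right sides are $-\partial\,\delta\mathcal H/\delta u$ and $-\partial\,\delta\mathcal H/\delta\rho$, where
$$
\mathcal H=\int\Big(\tfrac12u\,\mathcal K(\zeta)u+\int_0^\zeta YJ\,d\beta\Big)d\alpha .
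$$
Since $J$ is even and $Y$ is odd in $\beta$, we have $\mathcal H=\frac12\|U\|_0^2+\mathcal H_3+O(U^4)$ with
$$
\mathcal H_3=\tfrac12\int w^{-2}\rho\,\big(u^2-(\partial\mathcal K_0u)^2\big)\,d\alpha. \tag{2.2}
$$
Let $N(U)$ be the $L^2$ gradient of $\mathcal H-\frac12\|U\|_0^2$. Then (2.1) becomes
$$
\partial_tU+iA\big(U+N(U)\big)=0,\qquad
A=\begin{pmatrix}0&w^{-1/2}D\mathcal K_0^{1/2}\\ \mathcal K_0^{1/2}Dw^{-1/2}&0\end{pmatrix}. \tag{2.3}
$$
The operator $A$ is self-adjoint and elliptic of order $1/2$, and $iA$ is real. The first entry of $A^2$ is unitarily equivalent to the operator $G[0,b]$ of [CGLS].

We need to keep track of spatial localization. Let $m=\langle\varepsilon(\alpha-\tau)\rangle^{-1}$ with $\tau\in\mathbb R$. Then $|\partial^im|\le C_i\varepsilon^im$ and $m(\alpha)\le2\langle\alpha-\alpha'\rangle m(\alpha')$.

Littlewood–Paley pieces are convolutions with Schwartz kernels on scales at most one. Consequently products, pseudodifferential operators, paraproducts $T_af=\sum_{i\ge3}S_{i-3}a\,\Delta_if$ and the remainders of Bony's calculus [Me] satisfy their usual Sobolev estimates with weights. That is, if the arguments carry $m^{\ell_1},m^{\ell_2},\dots$, then the result carries $m^{\ell_1+\ell_2+\cdots}$. Conjugation by $m^\ell$ changes a pseudodifferential operator by $O(\varepsilon)$, at one order lower.

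**Definition 2.1.** A map $F$ is *local* from $H^j$ to $H^{j'}$ if $F(U)=\sum_{n\ge1}F_n(U,\dots,U)$ near $0$, with symmetric multilinear terms satisfying
$$
\|m^{\ell_1+\ell_2}F_n(U_1,\dots,U_n)\|_{j'}\le C^n\|m^{\ell_1}U_1\|_j\,\|m^{\ell_2}U_2\|_j\prod_{i\ge3}\|U_i\|_j
$$
for $|\ell_1|,|\ell_2|\le10$, uniformly in $\varepsilon$ and $\tau$. For $n=1$ the factor $U_2$ is absent and $\ell_2=0$.

Compositions, Neumann series and inverses of near-identity maps preserve locality. Indeed, each term is a tree of elementary operations, and we give each vertex the product of the weights of its leaves. The majorant series is then the same as without weights.

If $F$ is local and has no linear part, then for small $U$
$$
\|m^{-\ell}F'(U)f\|_{j'}\le C\|m^{-2\ell}U\|_j\,\|m^\ell f\|_j,\qquad 0\le\ell\le5. \tag{2.4}
$$
If $F$ has no quadratic part either, there is an extra factor $\|U\|_j$.

**Proposition 2.2.** *For $j\ge3$, the map $N$ is local from $H^j$ to $H^{j-1}$. There is $\sigma>0$ such that this remains true, uniformly and with holomorphic dependence on $\alpha_0$, when the coefficients $w,J,Y$ are translated by $\alpha_0\in\mathbb C$ with $|\operatorname{Im}\alpha_0|\le\sigma$.*

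*Proof.* We flatten the domain by $\beta=z+\varrho(\alpha,z)$, where $\varrho=\chi_0(z)e^{z\langle D\rangle}\zeta$. Here $\chi_0$ is smooth, equals one near $0$ and vanishes for $z\le-H/2$. On $\Sigma=\mathbb R\times(-H,0)$ the stream function $\varphi$ vanishes at the bottom and satisfies
$$
\int_\Sigma(I+\mathsf Q)\nabla\varphi\cdot\nabla\varsigma=\int_{\mathbb R}u\,\varsigma(\cdot,0)
$$
for all test functions $\varsigma$ vanishing at the bottom. The matrix $\mathsf Q$ is a power series in $\nabla\varrho$ without constant term, and it lies in the algebra $H^{j-1/2}(\Sigma)$.

For $\mathsf Q=0$ and an additional source $\int_\Sigma F\cdot\nabla\varsigma$, elliptic regularity gives
$$
\|\varphi\|_{H^{j+1/2}(\Sigma)}\le C\big(\|u\|_{j-1}+\|F\|_{H^{j-1/2}(\Sigma)}\big).
$$
This estimate persists after conjugation by $m^\ell$. A Neumann series now shows that $(q,V,B)\in H^j\times H^{j-1}\times H^{j-1}$ is a local function of $(\zeta,u)\in H^j\times H^{j-1}$.

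The remaining operations are Fourier multipliers and pointwise analytic functions. The coefficients $w,J,Y$ enter only through the latter, and they are periodic and holomorphic near the real axis. ∎

The next statement is the paralinearization of Alazard and Métivier [AM], with a local remainder. Define the good unknown
$$
W=\Psi(U)=U-\big(0,\mathcal K_0^{1/2}\partial T_B\zeta\big).
$$
For $j\ge3$, $\Psi$ is a local near-identity map of $H^j\times H^{j-1/2}$. In particular $\Psi$ and $\Psi^{-1}$ are local from $H^j$ to $H^{j-1/2}$.

**Proposition 2.3.** *Let $s\ge12$. In the variable $W$, equation (2.3) is*
$$
\partial_tW+\mathcal P_UW=\mathcal R(W),\qquad
\mathcal P_UW=T_{\mathsf V}\partial W+iA\big(W+(T_aW_1,0)\big). \tag{2.5}
$$
*The real coefficients $\mathsf V$ and $a$ are local functions of $U$, from $H^j$ to $H^{j-3}$ for $j\ge5$. The map $\mathcal R$ is local from $H^s$ to $H^s$ and has no linear part.*

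The proof is given in Section 6. System (2.5) has the symmetrizer $\operatorname{diag}(1+a,1)$. The usual iteration for symmetrizable paradifferential systems [Me, ABZ] therefore gives a unique solution $W\in C([0,1];H^s)$ for small data. It can be continued as long as $\|W\|_s$ stays small. Solutions are understood in this class.

### 2.2. Floquet theory

Let $A_k=e^{-ik\alpha}Ae^{ik\alpha}$ act on $L^2(\mathbb T)$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$ carries its normalized measure. This is an analytic self-adjoint family with compact resolvent. Its spectrum is $1$-periodic in $k$, and contains $0$ exactly when $k\in\mathbb Z$. Let $P$ be the orthogonal projection on the unit vector $\mathbf e=(w^{1/2},1)/\sqrt2$.

**Lemma 2.4.** *There is $0<\delta<1/4$ such that, for $|k|\le3\delta$, the operator $A_k$ has exactly two eigenvalues of modulus less than $10c_0\delta$. They are $\pm\omega_0(k)$, with analytic eigenprojections $P_\pm(k)$, and*
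$$
P_+(0)=P,\qquad \omega_0(k)=c_0(k-\nu k^3)+O(k^5). \tag{2.6}
$$
*For each real $\lambda$, the set of real $k$ with $c_0k+\lambda\in\operatorname{spec}A_k$ is discrete.*

*Proof.* The kernel of $A_0$ is spanned by $(w^{1/2},\pm1)$, and the compression of $\partial_kA_k$ to it has the eigenvalues $\pm c_0$ on these vectors. Rellich's theorem gives two analytic branches. They are opposite because $A$ is off-diagonal, and odd because $iA$ is real.

With $g(\xi)=\xi\tanh H\xi$, the eigenvalue equation is $g(D+k)f=\omega_0^2wf$. Normalizing $f_0=1$, we find $f_n=\omega_0^2w_n/g(n)+O(k^3)$ for $n\neq0$. The equation for $n=0$ becomes
$$
g(k)=\omega_0^2+\omega_0^4\sum_{n\ne0}\frac{|w_n|^2}{g(n)}+O(k^5),
$$
which gives (2.6).

The last assertion follows from the analytic Fredholm theorem once we have one $k$ outside the set. If $\lambda\notin c_0\mathbb Z$, take $k=-\lambda/c_0$. Otherwise reduce to $\lambda=0$ by periodicity and take $k=\delta$, using $\nu>0$. ∎

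For $|k|\le3\delta$ and $|\lambda|\le c_0\delta$ we can thus write
$$
\mathcal G(k,\lambda):=A_k(A_k-ck-\lambda)^{-1}
=-\frac{\omega_0\,P_+}{ck-\omega_0+\lambda}+\frac{\omega_0\,P_-}{ck+\omega_0+\lambda}+\mathcal G_r(k,\lambda), \tag{2.7}
$$
where $\mathcal G_r$ is analytic and bounded on each $H^j(\mathbb T)$. We decrease $\delta$ so that $c_0-\omega_0'(k)\simeq k^2$ on this range.

The operators $\mathcal G_r$ and $P_++P_-$ are given by contour integrals of the resolvent, and $P_+-P_-=A_k(P_++P_-)/\omega_0$. They therefore continue holomorphically under small complex translations of $w$. After decreasing $\sigma$, they are bounded with the additional Fourier weight $e^{\sigma|n|}$.

## 3. The solitary wave profile

We identify a function $f(\alpha,\xi)$ on the cylinder $\mathbb T\times\mathbb R$ with the family of its slices $f^\tau(\alpha)=f(\alpha,\alpha-\tau)$. The maps of Section 2 act slice by slice.

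Let $n,k$ be the Fourier variables dual to $\alpha,\xi$. Then $D$ becomes $n+k$ and $A$ becomes $A_k$. The norm $\|f\|_j=\|\langle n+k\rangle^j\hat f\|_{L^2}$ is the quadratic mean over $\tau$ of the norms of the slices, up to a constant. If $\hat f$ is supported in $|k|\le3\delta$, Sobolev's inequality in $\tau$ shows that the mean and the supremum are comparable, also with the weights $m^\ell$.

The function $U(\alpha,\alpha-ct)$ solves (2.3) when
$$
(A_k-ck)U+A_kN(U)=0. \tag{3.1}
$$
We solve a truncated version, from which the resonances are removed. Let $\chi(k)$ and $\tilde\chi(k)$ be smooth even cutoffs. They equal one on $|k|\le\delta$ and $|k|\le2\delta$, and are supported in $|k|\le2\delta$ and $|k|\le3\delta$, respectively. Let $\Pi$ project on $|n|\le1/\varepsilon$.

We use the scaled variables $X=\varepsilon\xi$, $K=k/\varepsilon$ and $\lambda=c_0\nu\varepsilon^3\Lambda$, and set
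$$
\mathcal G^\varepsilon(\Lambda)=\varepsilon^2\chi\,\Pi\,\mathcal G(k,\lambda)\,\Pi,\qquad
N^\varepsilon(\Phi)=\varepsilon^{-4}\tilde\chi N(\varepsilon^2\tilde\chi\Phi).
$$
Let $\mathcal Z^j$ be the space with norm
$$
\sum_{i\le10}\big\|\langle n\rangle^j\langle K\rangle e^{\sigma(|n|+|K|)}\partial_K^i\hat\Phi\big\|_{L^2},
$$
where $\sigma<1$. An equivalent norm is the sum of the norms of $\langle X\rangle^{10}\Phi(\alpha\pm i\sigma,X\pm i\sigma)$ in $H^1(\mathbb R;H^j(\mathbb T))$. Thus $\mathcal Z^j$ is an algebra for $j\ge1$. Finally put
$$
Q(X)=\tfrac32\operatorname{sech}^2(X/2),\qquad \Phi_0=\frac{4\sqrt2H\nu}{3\mu}\,Q\,\mathbf e,
$$
so that $Q-Q''=Q^2$.

**Proposition 3.1.** *There is a real $\Phi_\varepsilon=\Phi_0+O(\varepsilon)$ in $\mathcal Z^4$ such that*
$$
\Phi_\varepsilon+\mathcal G^\varepsilon(0)N^\varepsilon(\Phi_\varepsilon)=0. \tag{3.2}
$$
*The profile $U_\varepsilon=\varepsilon^2\Phi_\varepsilon(\alpha,\varepsilon\xi)$ satisfies (1.2). There is $\kappa_0>0$ such that, for every $j$ and $t$, with $m=\langle\varepsilon(\alpha-ct)\rangle^{-1}$,*
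$$
\|m^{-10}S\|_j+\|m^{-10}\partial_tS\|_j\le C_j\varepsilon^{3/2},\qquad
\|\partial_tS+iA(S+N(S))\|_j\le C_je^{-\kappa_0/\varepsilon}. \tag{3.3}
$$

*Proof.* **Step 1: the limit equation.** Let $\Phi$ be bounded in $\mathcal Z^4$. The slices of the complex translates of $\varepsilon^2\tilde\chi\Phi$ and $\varepsilon^2\tilde\chi\partial_X\Phi$ have weighted $H^4$ norms $O(\varepsilon^{3/2})$.

Translating a profile translates its slices, so Proposition 2.2 applies to them. The terms of $N$ of degree at least three are $O(\varepsilon^{9/2})$ on slices. Since $dX=\varepsilon\,d\xi$, they contribute $O(\varepsilon)$ to $N^\varepsilon(\Phi)$ in $\mathcal Z^3$.

By (2.2), the quadratic part $N_2^\varepsilon$ is a finite sum of terms $M_0[\,a(\alpha)\,M_1\Phi\cdot M_2\Phi\,]$. Here $a$ is analytic and periodic, and $M_i=M_i(n+\varepsilon K)\tilde\chi(\varepsilon K)$ has order at most $1/2$. It is therefore uniformly bounded from $\mathcal Z^4$ to $\mathcal Z^3$. Let $N_2^0$ be obtained by replacing each $M_i$ by $M_i(n)$. The difference of the symbols, with its derivatives in $K$, is
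$$
O\big(\langle n\rangle^{1/2}\min(1,\varepsilon\langle K\rangle)\big). \tag{3.4}
$$

In (2.7) with $\lambda=0$ the last two terms are smooth and bounded, and $\Pi$ gains one derivative at the cost $\varepsilon^{-1}$. By (2.6),
$$
\mathcal G^\varepsilon(0)=-\nu^{-1}(1+K^2)^{-1}P+O(\varepsilon)\quad\text{from }\mathcal Z^3\text{ to }\mathcal Z^4 .
$$
The factor $(1+K^2)^{-1}$ makes up for the loss in (3.4). Hence the left side $\mathcal F_\varepsilon(\Phi)$ of (3.2) differs by $O(\varepsilon)$ from
$$
\mathcal F_0(\Phi)=\Phi-\nu^{-1}(1-\partial_X^2)^{-1}PN_2^0(\Phi,\Phi).
$$
This holds on bounded sets of the complex space $\mathcal Z^4$, and hence also for the derivatives. From (2.2) we compute $\langle N_2^0(\mathbf e,\mathbf e),\mathbf e\rangle=3\mu/(4\sqrt2H)$. Therefore $\mathcal F_0(\Phi_0)=0$.

**Step 2: solving.** The derivative $\mathcal F_0'(\Phi_0)$ is a compact perturbation of the identity. On functions $\varphi(X)\mathbf e$ it acts as $(1-\partial_X^2)^{-1}L$, where $L=1-\partial_X^2-2Q$. Its kernel is spanned by $Q'\mathbf e$. This vector is not in the range, as we see by pairing $L\varphi=(1-\partial_X^2)Q'$ with $Q'$.

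The implicit function theorem gives a real $\Phi_\varepsilon=\Phi_0+O(\varepsilon)$ and a real number $r$ with $\mathcal F_\varepsilon(\Phi_\varepsilon)=r\,\chi Q'\mathbf e$. We pair this equation with $\partial_XN^\varepsilon(\Phi_\varepsilon)$.

The term $\Phi_\varepsilon$ contributes zero, because $N^\varepsilon$ is the gradient of a functional invariant under translations in $X$. The other term of $\mathcal F_\varepsilon$ contributes zero, because $\mathcal G^\varepsilon(0)$ is real, symmetric and commutes with $\partial_X$. On the right, the coefficient of $r$ tends to a nonzero multiple of $\int QQ'^2>0$. Thus $r=0$.

**Step 3: the residual.** By (3.2), $\tilde\chi\Phi_\varepsilon=\Phi_\varepsilon$. This and the bound in $\mathcal Z^4$ give (1.2) and the first part of (3.3). For $U=U_\varepsilon$, the left side of (3.1) equals
$$
A_k(1-\chi\Pi)N(U_\varepsilon)+(A_k-ck)\chi(1-\Pi)\mathcal G(k,0)\Pi N(U_\varepsilon).
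$$
Both $N(U_\varepsilon)$ and $\chi\mathcal G\Pi N(U_\varepsilon)$ are bounded in $L^2$ with the Fourier weight $e^{\sigma(|n|+|k|/\varepsilon)}$. On the support of $1-\chi\Pi$ this weight is at least $e^{\sigma\delta/\varepsilon}$. The residual is therefore exponentially small in all Sobolev norms on the cylinder, and so on each slice. ∎

## 4. Perturbation theory at bounded frequencies

Consider the linearized equation
$$
\partial_tR+iA\big(1+N'(S(t))\big)R=F. \tag{4.1}
$$
We write $\|f\|_{j,\gamma}$ for the norm of $e^{-\gamma t}f$ in $L^2(\mathbb R_t;H^j)$. Let $\mathbf 1_L$ be the space-time Fourier multiplier that keeps the points where both frequencies have modulus at most $L$.

**Proposition 4.1.** *For each $L\ge1$ there are $p_0,\kappa_1>0$ such that, for small $\varepsilon$ and $0<\gamma\le\varepsilon^{1/2}$, every solution of (4.1) with $\|R\|_{4,\gamma}<\infty$ satisfies*
$$
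\|\mathbf 1_L\,e^{-\gamma t}R\|_{L^2}\le\gamma^{-p_0}\big(\|F\|_{0,\gamma}+e^{-\kappa_1/\varepsilon}\|R\|_{4,\gamma}\big).
$$

### 4.1. Space-time Bloch decomposition

Every pair consisting of a spatial and a temporal frequency can be written uniquely as $(n+k,\ \lambda_r+ck)$, with $n\in\mathbb Z$, $k\in\mathbb R$ and $-c/2\le\lambda_r<c/2$. Thus
$$
R=\int e^{-i\lambda t}R_\lambda(\alpha,\alpha-ct)\,d\lambda_r,\qquad \lambda=\lambda_r+i\gamma,
$$
and Plancherel's theorem holds. Put $\mathcal B=N'(U_\varepsilon)$, which is symmetric on the cylinder, and $\omega=ck+\lambda$. Equation (4.1) becomes
$$
\mathcal LR_\lambda:=(A-\omega)R_\lambda+A\mathcal BR_\lambda=-iF_\lambda. \tag{4.2}
$$
We fix $\lambda$ and drop the subscript.

Give $\mathbb Z\times\mathbb R$ the distance $|n-n'|+|k-k'|/\varepsilon$, and divide it into cells $\{n\}\times[l\varepsilon,(l+1)\varepsilon)$. Conjugating $\mathcal B$ by a translation in $(\alpha,\xi)$ translates $U_\varepsilon$ and the coefficients. By Propositions 2.2 and 3.1, we may take imaginary translations of size $(\pm\sigma,\pm\sigma/\varepsilon)$. The conjugated operator still has norm $O(\varepsilon^{3/2})$ from $\|\cdot\|_4$ to $\|\cdot\|_3$.

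Choosing the signs suitably, we bound the blocks of $\mathcal B$, $A$ and $A\mathcal B$ from a cell $\Delta'\ni(n',k')$ to a cell $\Delta$ by $Ce^{-\sigma\operatorname{dist}(\Delta,\Delta')/2}$ times
$$
\varepsilon^{3/2}\langle n'+k'\rangle,\qquad \langle n'+k'\rangle^{1/2},\qquad \varepsilon^{3/2}\langle n'+k'\rangle^{3/2}, \tag{4.3}
$$
respectively. By Schur's test these operators have orders $1$, $1/2$ and $3/2$. They keep their bounds after conjugation by $e^{\phi}$ if $\phi$ has Lipschitz constant $\sigma_1\le\sigma/4$. Since $A$ is diagonal in $k$, its conjugate differs from $A$ by $O(\sigma_1)$ at order $1/2$.

Call $k_*$ *non-resonant with margin $d$* if
$$
\|f\|_{H^{1/2}(\mathbb T)}\le d^{-1}\|(A_k-ck-\lambda)f\|_{L^2(\mathbb T)}\qquad\text{for all } f \text{ and } |k-k_*|\le d.
$$
The next lemma allows us to cut a solution at such points.

**Lemma 4.2.** *Fix $0<d<1/4$. Suppose that the endpoints of $I\subset[-1/d,1/d]$ are non-resonant with margin $d$. Let $R_I$ be the restriction of a solution of (4.2) to $\Omega=\{|n|\le1/(2\varepsilon)\}\times I$. Then, with $\kappa_2=\kappa_2(d)>0$,*
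$$
\|\mathcal LR_I\|_0\le C\varepsilon^{-1}\|F\|_0+Ce^{-\kappa_2/\varepsilon}\|R\|_4. \tag{4.4}
$$

*Proof.* Regard $\Omega$ as a rectangle, and let $\mathcal C$ be the set of points within distance $d/\varepsilon$ of its boundary. Suppose $f$ is supported in $\mathcal C$. For each $k$, either $k$ is within $d$ of an endpoint, or $f(\cdot,k)$ is supported in $|n|\ge1/(4\varepsilon)$. Non-resonance in the first case, and ellipticity in the second, give
$$
\|f\|_{1/2}\le C\|(A-\omega)f\|_0 .
$$
Also $\|f\|_{3/2}\le C\varepsilon^{-1}\|f\|_{1/2}$.

Take $\phi=\sigma_1\min(\operatorname{dist}(\cdot,\partial\Omega),d/\varepsilon)$ and $f=1_{\mathcal C}e^{-\phi}R$. By (4.3),
$$
\|e^{-\phi}\mathcal Le^{\phi}f-(A-\omega)f\|_0\le C(\sigma_1+\varepsilon^{1/2})\|f\|_{1/2}.
$$
This is absorbed if $\sigma_1$ is small. On the other hand,
$$
e^{-\phi}\mathcal Le^\phi f=-ie^{-\phi}F-e^{-\sigma_1d/\varepsilon}\,e^{-\phi}\mathcal Le^{\phi}(1-1_{\mathcal C})R .
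$$
We need this identity only for $k$ within $d$ of $I$, where $\omega$ is bounded. It follows that $\|f\|_{1/2}\le C\|F\|_0+Ce^{-\sigma_1d/\varepsilon}\|R\|_4$. Hence $\|e^{-\phi}R\|_{3/2}$ is bounded by the right side of (4.4).

Finally $\mathcal LR_I=-i1_\Omega F+[A+A\mathcal B,1_\Omega]R$. The commutator only connects points on opposite sides of $\partial\Omega$. The distance between two such points is at least the distance from either of them to $\partial\Omega$. By (4.3) and Schur's test, the commutator term is at most $C\|e^{-\phi}R\|_{3/2}$. ∎

### 4.2. Long waves

We use the following theorem of Pego and Weinstein [PW, §2].

> For $0<a<1/\sqrt3$, the only eigenvalue of $\partial_XL$ on $L^2(e^{2aX}dX)$ with non-negative real part is zero. Its kernel is spanned by $Q'$, and its algebraic multiplicity is two.

Set $\mathcal E_+=\langle X\rangle^{5}L^2(\mathbb R;H^4(\mathbb T))$ and $\mathcal E_-=\langle X\rangle^{-5}L^2(\mathbb R;H^3(\mathbb T))$. Define
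$$
\mathcal B^\varepsilon=(N^\varepsilon)'(\Phi_\varepsilon)=\varepsilon^{-2}\tilde\chi\mathcal B\tilde\chi,\qquad
\mathcal M_\varepsilon(\Lambda)=1+\mathcal G^\varepsilon(\Lambda)\mathcal B^\varepsilon .
$$

**Lemma 4.3.** *The operators $\mathcal B^\varepsilon:\mathcal E_+\to\mathcal E_-$ are uniformly bounded. For $\operatorname{Im}\Lambda>0$ and $|\lambda|\le c_0\delta$,*
$$
\|\mathcal M_\varepsilon(\Lambda)^{-1}\|_{\mathcal E_+\to\mathcal E_+}\le C(1+|\Lambda|^{-2}).
$$

*Proof.* **Step 1: convergence.** By (2.4), $\mathcal B^\varepsilon=2N_2^\varepsilon(\Phi_\varepsilon,\cdot)+O(\varepsilon)$ from $\mathcal E_+$ to $\mathcal E_-$. This gives the first assertion. Put $\mathcal B^0=2N_2^0(\Phi_0,\cdot)$. The bound (3.4) is $O(\langle n\rangle^{1/2}\varepsilon^{1/2}\langle K\rangle^{1/2})$, and multiplication by an $H^1$ function of $X$ is bounded on $H^{-1/2}$. Hence
$$
\langle K\rangle^{-1/2}(\mathcal B^\varepsilon-\mathcal B^0)\to0\quad\text{in norm from }\mathcal E_+\text{ to }\mathcal E_-. \tag{4.5}
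$$

The term $\mathcal G_r$ of (2.7) contributes $O(\varepsilon)$ to $\mathcal G^\varepsilon:\mathcal E_-\to\mathcal E_+$, with its derivatives in $\Lambda$. For the other two terms we use
$$
(\theta+z)^{-1}=-i\int_0^\infty e^{it(\theta+z)}dt,\qquad\operatorname{Im}z>0 .
$$
Let $g(K)$ be an operator-valued symbol whose derivatives up to order five are bounded by $\bar g(K)$. Let $\theta(K)$ be real, with $\theta'>0$ and $|\theta^{(i)}|\le C_i\theta'$ for $i\ge2$ on the support of $g$. Five integrations by parts with $(1+t^2\theta'^2)^{-1}(1-it\theta'\partial_K)$, in the pairing of two Fourier transforms, give
$$
\|g\,e^{it\theta}\|_{\mathcal E_-\to\mathcal E_+}\le C\sup_K\bar g(K)\langle t\theta'(K)\rangle^{-5}. \tag{4.6}
$$

For the term $P_-$, take $\theta=(ck+\omega_0)/\varepsilon$ and $z=\lambda/\varepsilon$. Then $\theta'\simeq1$ and $\bar g\le C\varepsilon$. This term is therefore $O(\varepsilon)$, with two derivatives in $\Lambda$.

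The term $P_+$ is $-g_\varepsilon/(\theta_\varepsilon+\Lambda)$, where
$$
g_\varepsilon=\frac{\chi\,\omega_0\,\Pi P_+\Pi}{c_0\nu\varepsilon}\to\frac{KP}{\nu},\qquad
\theta_\varepsilon=\frac{ck-\omega_0}{c_0\nu\varepsilon^3}\to K+K^3,
$$
locally uniformly with all derivatives. Moreover $\theta_\varepsilon'\simeq\langle K\rangle^2$.

Apply (4.6) to $\langle K\rangle^{1/2}g_\varepsilon$, with $\bar g=C\langle K\rangle^{3/2}$. The bound is $Ct^{-3/4}$ for $t\le1$ and $Ct^{-5}$ for $t\ge1$. For fixed $t>0$, the part $|K|\ge K_1$ is uniformly small when $K_1$ is large, so the operators converge in norm.

By dominated convergence and (4.5), $\mathcal M_\varepsilon$ extends to the real axis as a $C^2$ function. It converges uniformly, with two derivatives, to
$$
\mathcal M_0(\Lambda)=1-\frac{K}{\nu(K+K^3+\Lambda)}\,P\mathcal B^0 .
$$
The same truncation in $K$ shows that $\mathcal M_0-1$ is compact. By the Riemann–Lebesgue lemma it tends to zero as $|\Lambda|\to\infty$.

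**Step 2: away from zero.** An element of the kernel of $\mathcal M_0(\Lambda)$ has the form $\varphi\,\mathbf e$, with
$$
\varphi=\frac{K}{K+K^3+\Lambda}(2Q\varphi).
$$
The function $Q\varphi$ decays exponentially. The denominator has positive imaginary part for $0<\operatorname{Im}K\le a$. Shifting the contour, we see that $\varphi\in L^2(e^{2aX}dX)$ and $\partial_XL\varphi=-i\Lambda\varphi$.

By the theorem above, $\mathcal M_0(\Lambda)$ is invertible for $\Lambda\neq0$ with $\operatorname{Im}\Lambda\ge0$. This proves the lemma outside any fixed neighbourhood of zero.

**Step 3: near zero.** The kernel of $\mathcal M_0(0)$ is spanned by $Q'\mathbf e$. As in Proposition 3.1, this vector is not in the range. Thus the bordered problem
$$
\mathcal M_\varepsilon(\Lambda)f=E_\varepsilon(\Lambda)\,Q'\mathbf e,\qquad \langle f,Q'\mathbf e\rangle=1
$$
has a unique solution $(f,E_\varepsilon)$ for small $\Lambda$ and $\varepsilon$. The scalar function $E_\varepsilon$ converges to $E_0$ in $C^2$, and $\|\mathcal M_\varepsilon^{-1}\|\le C(1+|E_\varepsilon|^{-1})$.

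We claim that $E_\varepsilon(0)=E_\varepsilon'(0)=0$ exactly. Differentiating (3.2) gives $\mathcal M_\varepsilon(0)\partial_X\Phi_\varepsilon=0$, so $E_\varepsilon(0)=0$.

Put $G=N^\varepsilon(\Phi_\varepsilon)$, so that $\partial_XG=\mathcal B^\varepsilon\partial_X\Phi_\varepsilon$. By the symmetry of $\mathcal B^\varepsilon$ and $\mathcal G^\varepsilon(0)$, pairing with $\partial_XG$ annihilates the range of $\mathcal M_\varepsilon(0)$. It does not annihilate $Q'\mathbf e$. Hence $E_\varepsilon'(0)$ is a multiple of
$$
\big\langle\partial_\Lambda\mathcal G^\varepsilon(0)\,\partial_XG,\ \partial_XG\big\rangle .
$$
The multiplier $K\partial_\Lambda\mathcal G^\varepsilon(0)$ is a real multiple of $\chi\Pi\,\partial_c\mathcal G(k,0)\Pi$. This is a bounded, real, symmetric operator commuting with $\partial_X$. Since $G$ is real, the pairing vanishes, and the claim follows.

Suppose now that $E_0''(0)=0$. As in Step 2, the first three Taylor coefficients of $f$ for $\varepsilon=0$ are multiples of $\mathbf e$ and lie in $L^2(e^{2aX}dX)$. Multiplying their equations by $K+K^3+\Lambda$ produces a Jordan chain of length three for $\partial_XL$. This contradicts the theorem above. Thus $E_0''(0)\ne0$, and $|E_\varepsilon(\Lambda)|\ge C^{-1}|\Lambda|^2$ near zero. ∎

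### 4.3. Proof of Proposition 4.1

We cover the range $|\operatorname{Re}\omega|\le L$ by three intervals $I_-,I_0,I_+$ in $k$ with non-resonant endpoints. We arrange that $\operatorname{Re}\omega$ stays away from zero on $I_\pm$. The outer endpoints exist by Lemma 2.4. The middle interval is chosen as follows.

- If $|\lambda_r|\le\lambda_0$, where $\lambda_0$ is a small constant, take $I_0=[-\delta/2,\delta/2]$. Its endpoints are non-resonant by (2.6).
- Otherwise $A_k$ is invertible at $k=-\lambda_r/c_0$. Take for $I_0$ a short interval about this point, all of whose points are non-resonant.

Each choice remains valid for nearby $\lambda_r$, for $c$ near $c_0$ and for all $\gamma>0$. By compactness, the margins and the other constants are uniform. In view of Lemma 4.2 and Plancherel's theorem, it suffices to prove, for each of the three intervals, that
$$
\|R_I\|_0\le\gamma^{-C}\big(\|\mathcal LR_I\|_0+e^{-\kappa_3/\varepsilon}\|R\|_0\big) \tag{4.7}
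$$
for some $\kappa_3>0$. Powers of $\varepsilon^{-1}$ are absorbed because $\gamma\le\varepsilon^{1/2}$.

*The intervals $I_\pm$.* Put $f=(1+\mathcal B)R_I$ and $\varpi=1_I(k)/\operatorname{Re}\omega$. Then
$$
\varpi\mathcal LR_I=\varpi Af-R_I-i\gamma\varpi R_I .
$$
Both $\langle\varpi Af,f\rangle$ and $\langle R_I,f\rangle$ are real. Taking imaginary parts gives the identity of wave action,
$$
\gamma\operatorname{Re}\langle\varpi R_I,f\rangle=-\operatorname{Im}\langle\varpi\mathcal LR_I,f\rangle .
$$
By (4.3), $\|f-R_I\|_0\le C\varepsilon^{1/2}\|R_I\|_0$. On $I$, the function $\varpi$ has one sign and $|\varpi|\simeq1$. Hence $\|R_I\|_0\le C\gamma^{-1}\|\mathcal LR_I\|_0$.

*A non-resonant $I_0$.* Here $\|R_I\|_{1/2}\le C\|\mathcal LR_I\|_0+C\varepsilon^{1/2}\|R_I\|_{1/2}$, which gives (4.7).

*The interval $I_0=[-\delta/2,\delta/2]$.* Since $\chi\Pi R_I=R_I$, we have
$$
\mathcal M_\varepsilon(\Lambda)R_I=\chi\Pi(A-\omega)^{-1}\mathcal LR_I-\chi\Pi\,\mathcal G\,(1-\Pi)\mathcal BR_I .
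$$
The operators $(A-\omega)^{-1}$ and $\chi\mathcal G$ have $L^2$ norm $O(\gamma^{-1})$. By (4.3), $(1-\Pi)\mathcal BR_I$ is exponentially small compared with $R_I$. On the range of $\Pi$, Sobolev norms in $\alpha$ cost only powers of $\varepsilon^{-1}$.

Since $|\Lambda|\ge\gamma$, Lemma 4.3 bounds $\|R_I\|_{\mathcal E_+}$ by the right side of (4.7). Finally $R_I=\mathcal M_\varepsilon R_I-\mathcal G^\varepsilon\mathcal B^\varepsilon R_I$, and $\mathcal B^\varepsilon$ maps $\mathcal E_+$ into $L^2$. This gives (4.7) with a larger $C$. ∎

## 5. High frequencies and nonlinear stability

### 5.1. The energy estimate

From now on $m=\langle\varepsilon(\alpha-ct)\rangle^{-1}$. Put $W_S=\Psi(S)$. By (3.3), it solves (2.5) up to an error $O(e^{-\kappa_0/\varepsilon})$ in each Sobolev norm we use.

Let $\mathcal Q(t)$ be the derivative at $W=W_S$ of the map $W\mapsto\mathcal R(W)-\mathcal P_{\Psi^{-1}(W)}W_S$. By (2.4) and (3.3),
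$$
\|m^{-1}\mathcal Q\Xi\|_s\le C\varepsilon^{3/2}\|m\Xi\|_s. \tag{5.1}
$$
The linearization of (2.5) at $W_S$, with a source term, is
$$
\partial_t\Xi+\mathcal P_S\Xi=\mathcal Q\Xi+F. \tag{5.2}
$$

**Lemma 5.1.** *Let $s\ge12$ be an integer. Let $\Xi$ solve (5.2), with the coefficients $\mathsf V_S,a_S$ of $\mathcal P_S$ replaced by real functions $\mathsf V,a$ such that*
$$
\|\mathsf V-\mathsf V_S\|_3+\|a-a_S\|_3+\|\partial_t(a-a_S)\|_3\le\varepsilon_1\le\varepsilon .
$$
*Then there is an energy $E(t)\simeq\|\Xi(t)\|_s^2$ satisfying*
$$
\dot E+C^{-1}\varepsilon\|m\Xi\|_s^2\le C\varepsilon\|m\Xi\|_{s-4}^2+C\varepsilon_1E+C\|F\|_sE^{1/2}. \tag{5.3}
$$

*Proof.* The operator $\mathcal D=(1+A^2)^s$ is diagonal, elliptic of order $s$, invertible, and commutes with $A$. Put $f=\mathcal D\Xi$ and $\Theta=\operatorname{diag}(1+a,1)$. Then $\|f\|_0\simeq\|\Xi\|_s$ and $\|mf\|_0\simeq\|m\Xi\|_s$.

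The functions $m^{-2}\mathsf V_S$, $m^{-2}a_S$ and $m^{-2}\partial_ta_S$ are $O(\varepsilon^{3/2})$ in $H^3$. Commuting $\mathcal D$ with the equation, and using (5.1), we obtain
$$
\partial_tf+\mathsf V\partial f+iA\Theta f=f_1+f_2,
$$
where
$$
\|m^{-1}f_1\|_0\le C\varepsilon^{3/2}\|m\Xi\|_s,\qquad \|f_2\|_0\le C\varepsilon_1\|\Xi\|_s+C\|F\|_s .
$$
Let $\vartheta=2+\arctan(\varepsilon(\alpha-ct))$ and $E=\int\vartheta\,\Theta f\cdot f$. Since $\partial_t\vartheta=-c\varepsilon m^2$,
$$
\begin{aligned}
\dot E={}&-c\varepsilon\int m^2\Theta f\cdot f+\int\big(\vartheta\,\partial_t\Theta+\partial(\vartheta\mathsf V\Theta)\big)f\cdot f\\
&+\langle[iA,\vartheta]\Theta f,\Theta f\rangle+2\langle\vartheta\Theta f,f_1+f_2\rangle .
\end{aligned}
$$
This computation is justified by the usual mollification. The second and fourth terms are at most
$$
C\varepsilon^{3/2}\|m\Xi\|_s^2+C\varepsilon_1E+C\|F\|_sE^{1/2}.
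$$

We have $|\partial^i\vartheta|\le C_i\varepsilon m^2$ for $i\ge1$. So $m^{-1}[A,\vartheta]m^{-1}$ is $O(\varepsilon)$ as an operator of order $-1/2$. The third term is therefore at most $C\varepsilon\|m\Xi\|_s\|m\Xi\|_{s-1/2}$. Interpolating between $H^s$ and $H^{s-4}$, and using the first term, gives (5.3). ∎

In particular (5.2) is well posed in $H^s$, with growth rate at most $C\varepsilon$.

### 5.2. Linear stability

**Proposition 5.2.** *Let $s\ge12$ be an integer. There are $p_1,\kappa_4>0$ such that, for $\varepsilon^{-1}\le T\le e^{\kappa_4/\varepsilon}$, the solutions of (5.2) with $F=0$ satisfy*
$$
\|\Xi(t)\|_s\le CT^{p_1}\|\Xi(t_0)\|_s,\qquad 0\le t-t_0\le T .
$$

*Proof.* First let $\Xi$ solve (5.2) on $\mathbb R$ and vanish for large negative $t$. Assume that $\|\Xi\|_{s,\gamma}<\infty$, where $\gamma\le\varepsilon^{1/2}$. Integrating (5.3) against $e^{-2\gamma t}$ gives
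$$
\gamma\|\Xi\|_{s,\gamma}^2+\varepsilon\|m\Xi\|_{s,\gamma}^2\le C\varepsilon\|m\Xi\|_{s-4,\gamma}^2+C\gamma^{-1}\|F\|_{s,\gamma}^2. \tag{5.4}
$$

Put $R=(\Psi^{-1})'(W_S)\Xi$. By the chain rule, $R$ solves (4.1) with the source
$$
\tilde F=(\Psi^{-1})'(W_S)F+(\Psi^{-1})''(W_S)[r_S,\Xi],
$$
where $r_S$ is the residual of $W_S$ in (2.5). By locality,
$$
\|\tilde F\|_{s-3}\le C\|F\|_s+Ce^{-\kappa_0/\varepsilon}\|\Xi\|_s,\qquad
\|m\Xi\|_{s-4}\le C\|mR\|_{s-3},\qquad \|mR\|_{s-1}\le C\|m\Xi\|_s .
$$

We split $f=e^{-\gamma t}mR$ by means of $\mathbf 1_L$. Its part at high frequency is bounded in $L^2H^{s-3}$ by $L^{-1}$ times the norms of $\partial f$ and $\partial_tf$. By (4.1), this is at most
$$
CL^{-1}\big(\|mR\|_{s-1,\gamma}+\|\tilde F\|_{s-3,\gamma}\big),
$$
with $C$ independent of $L$. We fix $L$ so large that the first term is absorbed in (5.4).

The Fourier transform of $\langle X\rangle^{-1}$ is integrable and decays exponentially. Hence $\mathbf 1_L\,m\,(1-\mathbf 1_{2L})$ has exponentially small norm, and Proposition 4.1 controls $\mathbf 1_Lf$. Altogether, for some $p_2,\kappa_5>0$,
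$$
\|\Xi\|_{s,\gamma}\le\gamma^{-p_2}\big(\|F\|_{s,\gamma}+e^{-\kappa_5/\varepsilon}\|\Xi\|_{s,\gamma}\big).
$$
With $p_1=p_2+1$ and $\kappa_4=\kappa_5/p_1$, it follows that
$$
\|\Xi\|_{s,\gamma}\le\gamma^{-p_1}\|F\|_{s,\gamma}\qquad\text{for } \gamma_0:=e^{-\kappa_4/\varepsilon}\le\gamma\le\varepsilon^{1/2}. \tag{5.5}
$$

Next we remove the finiteness assumption when $F$ has compact support in time. The assumption holds for $\gamma=\varepsilon^{1/2}$, because the growth rate is at most $C\varepsilon$. Let $\gamma'=\gamma_0^{p_1+1}$ and $\gamma\ge\gamma_0$, and suppose that it holds for $\gamma+\gamma'$.

Apply (5.5) to $g\,\Xi$, where $g(t)=\min(1,e^{-\gamma'(t-t_1)})$. The additional source $g'\Xi$ contributes at most $\gamma_0\|g\Xi\|_{s,\gamma}$, and is absorbed. Letting $t_1\to\infty$ shows that $\|\Xi\|_{s,\gamma}<\infty$. After finitely many such steps we reach every $\gamma\ge\gamma_0$.

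Finally let $\Xi$ be a solution with $F=0$. Multiply it by a cutoff that rises from $0$ to $1$ on $[t_0,t_0+1]$, and apply (5.5) with $\gamma=1/T$. This bounds $\Xi$ in $L^2([t_0,t_0+T];H^s)$. The pointwise bound follows, since growth over unit intervals is bounded. ∎

### 5.3. Proof of Theorem 1.1

Take $p_1$ and $\kappa_4$ from Proposition 5.2 at the level $s-1$. Set $p=p_1+3$ and $\kappa=\min(\kappa_4,\kappa_0/(2p))$. Let
$$
\Xi=\Psi(U)-W_S,\qquad \Delta=\|U(0)-S(0)\|_{s+1}+e^{-2p\kappa/\varepsilon}.
$$
Then $\|\Xi(0)\|_s\le C\Delta$ and $\Delta\le2T^{-2p}$. Suppose that the solution exists on $[0,t_*]\subset[0,T]$, with
$$
M:=\sup_{[0,t_*]}\|\Xi\|_s\le T^{-p}.
$$

Subtracting the equations for $\Psi(U)$ and $W_S$ gives
$$
\partial_t\Xi+\mathcal P_U\Xi=\mathcal Q\Xi+F,\qquad \|F\|_s\le C(M^2+\Delta).
$$
Moreover $\|(\mathcal P_U-\mathcal P_S)\Xi\|_{s-1}\le CM^2$. Duhamel's formula and Proposition 5.2 yield
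$$
\sup_{[0,t_*]}\|\Xi\|_{s-1}\le CT^{p_1+1}(\Delta+M^2).
$$

To recover the lost derivative, apply Lemma 5.1 to the equation with $\mathcal P_U$. Expressing $\partial_tU$ and $\partial_tS$ through (2.3) and (3.3), we may take $\varepsilon_1=C(M+\Delta)$. Integration gives
$$
M^2\le C\Delta^2+CT^{2p_1+3}(\Delta+M^2)^2+CT(M+\Delta)M^2+CT\Delta M .
$$
Since $M\le T^{-p_1-3}$ and $T\ge1/\varepsilon$ is large, the terms of degree three and four in $M$, and the term $T\Delta M^2$, are absorbed. Hence
$$
M\le CT^{p-1}\Delta\le CT^{-p-1}.
$$
This improves the assumption on $M$. By continuity and the continuation criterion, the solution exists on $[0,T]$. The inequality $\|U-S\|_{s-1}\le C\|\Xi\|_s$ then gives (1.3). ∎

## 6. Proof of Proposition 2.3

Let $j=s-1$. We write $\equiv$ for equality up to a local function of $U\in H^j$ with values in $H^{j+4}$, or in $L^2_zH^{j+4}$ on the strip. All the remainders of Bony's calculus that occur below lie in $H^{2j-6}\subset H^{j+4}$. They are local by Section 2.1. Analytic functions of $\zeta$ are paralinearized term by term in their power series.

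**The flux.** We use the flattening of Proposition 2.2. Let $\Upsilon$, $f$ and $f_1$ be the complex potential and its first two complex derivatives, regarded as functions on $\Sigma$. With $a_1=1+i\partial\varrho$ and $a_2=i(1+\partial_z\varrho)$, we have
$$
\partial\Upsilon=a_1f,\qquad \partial_z\Upsilon=a_2f,\qquad \partial f=a_1f_1,\qquad \partial_zf=a_2f_1 .
$$
Let $T_1=1+iT_{\partial\varrho}$ and $T_2=i(1+T_{\partial_z\varrho})$. Bony's decomposition gives
$$
g:=\partial(\Upsilon-iT_f\varrho)\equiv T_1(f-iT_{f_1}\varrho),\qquad
\partial_z(\Upsilon-iT_f\varrho)\equiv T_2(f-iT_{f_1}\varrho).
$$
Write $T_2T_1^{-1}=i+\mathsf M$. The operator $\mathsf M$ is a power series in $T_{\nabla\varrho}$, and is small on each Sobolev space involved. Then
$$
(\partial_z+D-\partial\mathsf M)g\equiv0 .
$$

Let $\Pi_+$ be a smooth multiplier equal to one at frequencies at least $1$ and to zero at frequencies at most $1/2$. It commutes with paraproducts, since these preserve the sign of the frequency and ignore low frequencies.

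Let $\chi_1(z)$ equal one for $z\ge-3H/5$ and zero for $z\le-4H/5$. Near the support of $\chi_1'$ we have $\varrho=0$ and $g$ is holomorphic, so $\chi_1'g\equiv0$. Thus $\tilde g=\chi_1\Pi_+g$ has zero data at $z=-H$ and satisfies
$$
(\partial_z+\ell(D)-\partial\mathsf M)\tilde g\equiv0 .
$$
Here $\ell\simeq\langle\cdot\rangle$ is a smooth symbol that agrees with the identity function on $[1/2,\infty)$.

The forward solution operator of $\partial_z+\ell(D)$ maps $L^2_zH^i$ to $L^2_zH^{i+1}\cap C_zH^{i+1/2}$, also with weights. A Neumann series in $\mathsf M$ shows that $\Pi_+g(\cdot,0)\equiv0$.

At the surface $f=V-iB$, so
$$
g(\cdot,0)=v+i\partial(q-T_V\zeta),\qquad v:=u-\partial T_B\zeta .
$$
Both $v$ and $q-T_V\zeta$ are real, and $\mathcal K_0$ agrees with $|D|^{-1}$ at high frequency up to a smoothing operator. Therefore
$$
q\equiv\mathcal K_0v+T_V\zeta. \tag{6.1}
$$

**The Bernoulli equation.** Put $\mathsf V=V/J$. Let $B_t$ denote the derivative of $B$ along the vector field (2.3). By (2.1), $\partial_tv=\partial\Gamma$, where
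$$
\Gamma=B\partial_t\zeta-T_B\partial_t\zeta-T_{B_t}\zeta-Y-\frac{V^2+B^2}{2J}.
$$
We have $B\partial_t\zeta-T_B\partial_t\zeta\equiv T_{\partial_t\zeta}B$ and $\partial_t\zeta=B/J-\mathsf V\partial\zeta$. Paralinearizing the last two terms of $\Gamma$ gives
$$
\Gamma\equiv-T_{\mathsf V}(V+T_{\partial\zeta}B)-T_{B_t+\mathsf a_1}\zeta,\qquad
\mathsf a_1=\partial_\beta Y+\tfrac12(V^2+B^2)\,\partial_\beta(1/J).
$$
From $u=V+B\partial\zeta$ we get $V+T_{\partial\zeta}B\equiv v+T_{\partial B}\zeta$. Hence
$$
\Gamma\equiv-T_{\mathsf V}v-T_{\mathsf a}\zeta,\qquad \mathsf a=\mathsf a_1+B_t+\mathsf V\partial B. \tag{6.2}
$$

**Conclusion.** Define $a=w\,\mathsf a/J-1$. It vanishes at rest, where $\mathsf a=w$ and $J=w^2$. By Proposition 2.2 and its proof, $\mathsf V$ and $a$ have the stated locality.

We have $W=(w^{-1/2}\rho,\mathcal K_0^{1/2}v)$ and $\zeta\equiv T_{1/J}\rho$. Thus $T_{\mathsf a}\zeta\equiv w^{-1/2}(1+T_a)W_1$. Inserting (6.1) in $\partial_t\rho=-\partial q$, and (6.2) in $\partial_tv=\partial\Gamma$, gives (2.5).

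The term $\mathcal R$ consists of two kinds of terms. The first are the smooth remainders above, composed with $\Psi^{-1}$. The second come from commuting $T_{\mathsf V}\partial$ with $w^{-1/2}$ and $\mathcal K_0^{1/2}$, and from moving $\partial$ across paraproducts. They are operators of order zero in $W$ with local coefficients.

Both kinds are local from $H^s$ to $H^s$. The linear part of $\mathcal R$ vanishes, because $\Psi'(0)$ is the identity and the linear part of (2.3) is $\partial_tU+iAU$. ∎
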